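\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sm}{\setminus}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[$3$-Coloring Graphs Excluding a Fat Minor]{Three Colors Suffice for Graphs Excluding a Fat Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\sloppy

\begin{abstract}
We show that for every $t$ there is a constant $C$ such that, for all $q$, every graph with no $q$-fat $K_t$ minor has a $3$-coloring whose monochromatic $q$-components have weak diameter at most $Cq$. Hence every class of graphs excluding a fat minor, or an induced minor, has asymptotic dimension and Assouad--Nagata dimension at most $2$. This bound is optimal, and it answers a question of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot, and Scott. The previous bound for fat minors was exponential in $t$. The proof is elementary, and the theorem also holds for length spaces.
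\end{abstract}
\maketitle

\section{Introduction}

Esperet and Joret~\cite{EJ} proved that planar graphs of bounded degree have $3$-colorings with monochromatic components of bounded size. By the HEX Lemma, two colors are not enough. They asked whether three colors suffice for the bounded-degree graphs of any proper minor-closed class, and Liu and Oum~\cite{LO} confirmed this using the Graph Minor Structure Theorem. It has since become clear that these are theorems about dimension, in which the degree only serves to turn a bound on diameter into a bound on size.

The \emph{weak diameter} of a set of vertices is the supremum of their pairwise distances in the whole graph. Given a coloring and an integer $r\ge1$, join two vertices of the same color if they are at distance at most $r$. The components of the resulting graph are the \emph{monochromatic $r$-components}. A class of graphs has \emph{asymptotic dimension} at most $n$, in the sense of Gromov~\cite{Gro}, if there is a function $f$ such that, for every $r$, every graph in the class has an $(n+1)$-coloring whose monochromatic $r$-components have weak diameter at most $f(r)$. It has \emph{Assouad--Nagata dimension} at most $n$ if $f$ can be chosen linear. Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot, and Scott~\cite{BBE} proved that proper minor-closed classes have asymptotic dimension at most $2$. Distel~\cite{Dis} and Liu~\cite{Liu} proved the same for Assouad--Nagata dimension.

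The conclusion of these theorems concerns only the large-scale geometry of a graph, while their hypothesis is destroyed by local changes, such as adding both diagonals to each square of a grid. The large-scale form of the hypothesis is the following. A \emph{$q$-fat model} of a finite graph $H$ in a graph $G$ consists of connected vertex sets $B_v$ ($v\in V(H)$) and $P_e$ ($e\in E(H)$) such that $P_e$ meets $B_v$ whenever $v$ is an end of $e$, and any other two of these sets are at distance at least $q$. If such a model exists, $H$ is a \emph{$q$-fat minor} of $G$. Ordinary minors are the case $q=1$.

\begin{quest}[Bonamy et al.~\cite{BBE}]\label{quest}
Is there a constant $n$ such that, for all $q$ and $H$, the class of graphs with no $q$-fat $H$ minor has asymptotic dimension at most $n$?
\end{quest}

This does not reduce to the minor-closed case: Albrechtsen and Davies~\cite{AD} showed that such a class need not be quasi-isometric to any proper minor-closed class. Hickingbotham~\cite{Hic} obtained the bound $2$ for hereditary classes of bounded degree excluding a fat minor. The closest earlier result is a recent theorem of Hickingbotham, Illingworth, Micek, and Walczak~\cite{HIMW}, who showed that graphs with no $q$-fat $H$ minor have Assouad--Nagata dimension at most $2^{|V(H)|}-1$. This settled a conjecture of Georgakopoulos and Papasoglu~\cite{GP}. To our knowledge, no bound independent of $H$ was known. We answer Question~\ref{quest} with $n=2$.

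\begin{thm}\label{thm:intro}
For every $t$ there is a constant $C$ such that, for every integer $q\ge1$, every graph with no $q$-fat $K_t$ minor has a $3$-coloring in which each monochromatic $q$-component has weak diameter at most $Cq$.
\end{thm}

Let $t=|V(H)|$. A graph with no $q$-fat $H$ minor has no $r$-fat $K_t$ minor for any $r\ge q$. Also, a $2$-fat model of $H$ yields $H$ as an induced minor: for each edge $e=uv$, add to $B_u$ the interior of a shortest $B_u$--$B_v$ path within $P_e$. This gives the following.

\begin{cor}\label{cor:dim}
For all $q$ and $H$, the class of graphs with no $q$-fat $H$ minor has Assouad--Nagata dimension, and hence asymptotic dimension, at most $2$. So does the class of graphs with no induced $H$ minor.
\end{cor}

Triangular grids show that $2$ is optimal whenever $H$ is not planar. Corollary~\ref{cor:dim} contains the dimension bounds quoted above and, apart from the values of the constants, the $3$-coloring theorems of~\cite{EJ,LO}. Our proof uses none of these results, and it needs neither the structure theorem nor the grid theorem.

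Section~\ref{sec:prelim} sets up a notion of colored separator, and Section~\ref{sec:main} proves Theorem~\ref{thm:intro}. Length spaces are treated in Section~\ref{sec:length}, and Section~\ref{sec:conclusion} contains two questions.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:main} we fix integers $t\ge2$ and $q\ge1$ and a connected, possibly infinite, graph $G$ with no $q$-fat $K_t$ minor. No constant will depend on $q$ or $G$. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. Paths are identified with their vertex sets, and a \emph{geodesic} is a shortest path in $G$.

\emph{We give every edge length $1/q$}, and write $d$ for the resulting distance. Two sets are \emph{far} from each other if they are at distance at least $1$, and \emph{near} otherwise. Thus the sets of a fat model are required to be far. A set is \emph{$a$-spread} if its elements are pairwise at distance more than $a$. We write $N_a(X)$ for the set of vertices at distance at most $a$ from $X$. The radius $a$ will always be an integer, so a path that enters $N_a(X)$ from outside does so at distance exactly $a$ from $X$.

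Let $Z\subseteq V(G)$, and let $\mu$ be a pseudometric on $Z$ in which adjacent vertices are at distance at most $1$. Let $R\ge1$. An \emph{$R$-link} of $Z$ is a connected subset of $Z$ of $\mu$-diameter at most $R$. Two vertices or sets are \emph{$R$-linked} if some $R$-link meets both. If an $R$-link meets an $R'$-link, their union is an $(R+R')$-link. An \emph{$R$-chain} is a finite sequence of vertices in which consecutive terms are $R$-linked. A set $X\subseteq Z$ is \emph{$(R,D)$-small} if every $R$-chain with all its terms in $X$ has its ends at $\mu$-distance at most $D$. In that case $X\cap Y$ is also $(R,D)$-small in $Y$, for every $Y\subseteq Z$.

The next observation is the usual finite union argument (see~\cite{BD}).

\begin{obs}\label{obs:union}
If $X$ is $(R,D)$-small and $X'$ is $(D+2R,D')$-small, then $X\cup X'$ is $(R,D'+2D+2R)$-small.
\end{obs}
\begin{proof}
In an $R$-chain in $X\cup X'$, a run of consecutive terms outside $X'$ has $\mu$-diameter at most $D$. So the terms in $X'$, if any, form a $(D+2R)$-chain, whose ends are within $\mu$-distance $D+R$ of the ends of the given chain.
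\end{proof}

An \emph{$(R,D)$-cut} of $Z$ is a set $S\subseteq Z$ together with three $(R,D)$-small sets $V_1,V_2,V_3\subseteq Z$ such that
\begin{itemize}
\item every vertex of $S$ lies in at least one of them, and
\item every vertex of $Z\sm S$ that is $R$-linked to $S$ lies in at least two.
\end{itemize}
We say that the vertices of $V_i$ \emph{have color $i$}. Covering points several times is a standard device in dimension theory (see~\cite{BDLM}). Here it will allow us to forbid any one color next to $S$.

The \emph{pieces} of the cut are the vertex sets of the components of $G[Z\sm S]$. For a family $\calX$ of sets and $C\ge1$, we say that $Z$ \emph{splits into members of $\calX$ with constant $C$} if for every $R\ge1$ it has an $(R,CR)$-cut with all its pieces in $\calX$. The empty cut shows that $Z$ splits into its components.

\begin{lem}\label{lem:split}
The following hold.
\begin{enumerate}[(i)]
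\item Suppose that $Z$ splits with constant $C$ into sets each of which splits into members of $\calX$ with constant $C'$. Then $Z$ splits into members of $\calX$ with constant $(C+2)(C'+2)$.
\item Suppose that $Z$ splits into members of $\calX$ with constant $C$. Let $Y\subseteq Z$ and $a\ge1$. Then $Y$ splits with constant $(a+1)C$ into sets $Y'$ for which a single member of $\calX$ contains all the $a$-links of $Z$ meeting $Y'$.
\item If $B\subseteq Z$ has $\mu$-diameter at most $1$, then $Z$ splits with constant $3$ into sets disjoint from $B$.
\item If $Z$ is connected and $x,y\in Z$, then $Z$ splits with constant $9$ into sets $X$ for which some connected subset of $Z\sm X$ contains $x$ and $y$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R\ge1$.

(i) Let $R'=(C'+2)R$. Take an $(R',CR')$-cut $S$ of $Z$ and an $(R,C'R)$-cut $S_X$ of each piece $X$, as in the hypothesis. Erase the colors given by the cuts $S_X$ from all vertices that are $R$-linked to $S$. These vertices have two colors from $S$ anyway. The $R$-links through any other vertex of $X$ stay in $X$. Therefore the vertices that still have color $i$ from some $S_X$ form an $(R,C'R)$-small subset of $Z$. By Observation~\ref{obs:union}, the set $S\cup\bigcup_X S_X$ with all remaining colors is the desired cut.

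(ii) Let $R'=(a+1)R$, and take an $(R',CR')$-cut $S$ of $Z$ with pieces in $\calX$. Let $S'$ consist of the vertices of $Y$ that are $a$-linked to $S$ in $Z$. As $R+a\le R'$, the same colors make $S'$ an $(R,CR')$-cut of $Y$. The $a$-links of $Z$ meeting a given piece of $S'$ have a connected union that avoids $S$, so they lie in one piece of $S$.

(iii) Let $S=B$, and give all three colors to the vertices $R$-linked to $B$.

(iv) Let $f(v)$ be the least number of steps in an $R$-chain from $x$ to $v$, and let $x=v_0,\dots,v_n=y$ be a shortest $R$-chain. Let $S$ be the union of $\{x\}$ and of one $R$-link for each step of this chain, so that $S$ is connected. A vertex $v$ that is $R$-linked to $S$ is within two steps of some $v_k$. Hence $|f(v)-k|\le2$ and $\mu(v,v_k)\le2R$. Give $v$ the two colors $i$ with $f(v)\not\equiv i\pmod 3$. On an $R$-chain of color $i$, the function $f$ takes at most two consecutive values. So the indices $k$ of its ends differ by at most $5$, and its ends are at $\mu$-distance at most $9R$.
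\end{proof}

We will also need a lemma about intervals.

\begin{lem}\label{lem:intervals}
Let $\Pi$ be a finite set of vertices, and assign to each $b\in\Pi$ a non-empty finite interval $I_b$ of integers. Suppose that every $a$-spread subset of $\Pi$ whose intervals have a common point has at most $m$ elements. Then $\Pi$ can be partitioned into at most $4^m$ classes so that any two vertices of the same class with intersecting intervals are at distance at most $2a$.
\end{lem}
\begin{proof}
We use induction on $m$. If $m=0$ then $\Pi$ is empty, so let $m\ge1$. Define intervals $J_1,J_2,\dots$ as follows. Let $n_i$ be the least integer that lies in some $I_b$ but not in $J_1\cup\dots\cup J_{i-1}$. Among the intervals containing $n_i$, let $I_{w_i}$ end last, and put $J_i=[n_i,\max I_{w_i}]$. Let $\Pi_i$ be the set of vertices whose interval starts in $J_i$. If such an interval goes beyond $J_i$, then it contains $n_{i+1}$ and so ends in $J_{i+1}$. We can therefore use one set of classes for all odd $i$ and another for all even $i$.

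Put the vertices of $\Pi_i$ within distance $a$ of $w_i$ into one class. The rest of $\Pi_i$ satisfies the hypothesis with $m-1$. Indeed, if some of its intervals have a common point, then they all contain the largest of their left ends, which lies in $I_{w_i}$. Altogether we use at most $2(1+4^{m-1})\le4^m$ classes.
\end{proof}

\section{Proof of the main Theorem}\label{sec:main}

Our goal is a cut of $V(G)$ with no pieces. Here is an outline. Suppose that $t$ pairwise far connected sets lie next to the region to be colored. We try to join them in pairs through the region, cutting out each joining path by Lemma~\ref{lem:split}(iv). The attempt must fail, so every piece loses access to one of the $t$ sets. We then deduce the same statement for fewer and fewer sets. To pass from $j+1$ sets to $j$, we let the extra set $U$ grow through the region. It advances up to the pieces that have lost access to $U$, and leaves behind those that have lost access to another set. When $j=0$, nothing is left behind.

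There is one serious difficulty. A piece can lose access to $U$ and still be close to $U$, because every short path from the piece to $U$ passes near one of a few obstructing sets. If this happens many times in a row, the obstructing sets and the short paths resemble the rows and columns of a wall. Lemma~\ref{lem:wall} then reroutes the short paths along one row to a sparse set of \emph{portals}, which cannot be obstructed in the same way. The detours may be arbitrarily long, and this is why we measure diameters with an auxiliary pseudometric $\mu$.

Several ingredients have precedents. Building a minor out of shortest paths goes back to Andreae~\cite{And}. Our induction is modeled on arguments for ordinary minors in~\cite{ISW,DHH}, and the nested rows recall the iterated layerings of Klein, Plotkin, and Rao~\cite{KPR}. Claim~\ref{cl:flat} is a version of the classical fact that a wall with many jumps has a large clique minor, which is also used in~\cite{Hic}. Forbidding the three colors in three consecutive layers is taken from~\cite{EJ}.

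\medskip

For an integer $c\ge2$, define
\begin{equation}\label{eq:const}
s=\binom t2 4^t,\qquad \ell=100c(s+1),\qquad h_k=\ell-100ck\quad(0\le k\le s+1).
\end{equation}
If $\sigma$ is a geodesic, $\sigma(i)$ denotes its vertex at distance $i$ from its start, and $\sigma[i,i']$ denotes its subpath from $\sigma(i)$ to $\sigma(i')$.

\begin{lem}\label{lem:wall}
Let $Q$ be a non-empty set of vertices, each at distance exactly $\ell$ from a set $U$. For $x\in Q$, let $\sigma_x$ be a geodesic of length $\ell$ from $x$ to $U$. Let $O_1,\dots,O_s$ be connected sets such that
\begin{itemize}
\item[(W1)] $d(O_k,O_{k'})\ge99c$ for $k\ne k'$;
\item[(W2)] every $\sigma_x$ is near every $O_k$; and
\item[(W3)] $d(O_k,\sigma_x(i))\ge|i-h_k|-c$ for all $k$, $x$, and $i$.
\end{itemize}
Then for some $k$, writing $h=h_k$, $O=O_k$, and $p_x=\sigma_x(h)$, there exist
\begin{itemize}
\item a set $\Pi\subseteq Q$ of \emph{portals}, with $d(p_b,p_{b'})\ge20c$ for distinct $b,b'\in\Pi$;
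\item for each $x\in Q$, a portal $\pi(x)$ and a path $\rho_x\subseteq N_{2c}(O)$ from $p_x$ to $N_{4c}(p_{\pi(x)})$; and
\item a partition of $Q$ into at most $4^{22t}$ classes,
\end{itemize}
such that the connected sets
$$\Gamma_x=\sigma_x[0,h]\cup\rho_x\cup N_{5c}(p_{\pi(x)})$$
have the following property: if $x$ and $y$ are in the same class and $d(\Gamma_x,\Gamma_y)\le3c$, then $d(x,y)\le16\ell$.
\end{lem}
\begin{proof}
By (W3),
\begin{equation}\label{eq:level}
\text{if $v\in N_a(O_k)$ and $d(v,\sigma_x(i))\le a'$, then $|i-h_k|\le a+a'+c$.}
\end{equation}
With (W2) and $c\ge2$, this gives $\sigma_x(h_k)\in N_{2c}(O_k)$. It also shows that
\begin{equation}\label{eq:near}
\text{a vertex of $N_{2c}(O_k)$ that is near $\sigma_x$ is within distance $4c$ of $\sigma_x(h_k)$.}
\end{equation}
Let $W_k=N_{30c}(O_k)$. These sets are pairwise far by (W1). For $A\subseteq Q$, let $H_k(A)$ be the graph on $A$ in which $x$ and $y$ are adjacent if some connected subset of $W_k$ contains $\sigma_x(h_k)$ and $\sigma_y(h_k)$ and is far from $\sigma_z$ for all $z\in A\sm\{x,y\}$.

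If $A$ is $3\ell$-spread, then the paths $\sigma_x$ ($x\in A$) are pairwise at distance more than $\ell$, and $H_k(A)$ is connected. To see the latter, partition $A$ into two non-empty parts. Among the paths in $N_{2c}(O_k)$ with one end near some $\sigma_x$ and the other near some $\sigma_y$, where $x$ and $y$ are in different parts, take a shortest one. Its internal vertices are far from every $\sigma_z$ with $z\in A$. By~\eqref{eq:near}, its ends can be joined to $\sigma_x(h_k)$ and $\sigma_y(h_k)$ by geodesics of length at most $4c$. Hence $xy$ is an edge.

\begin{claim}\label{cl:flat}
For some $k$, there is no $6\ell$-spread set $A\subseteq Q$ of size $2t$ such that $H_k(A)$ is complete.
\end{claim}
\begin{proof}
Suppose that there is such a set $A_k$ for every $k$. Place $t$ tokens on distinct vertices of $A_1$. We perform $s$ steps, during which the positions of the tokens remain $3\ell$-spread. At step $k$ we either do nothing, or do one of the following:
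\begin{itemize}
\item \emph{move} one token from $x$ to an unoccupied vertex $y$, where $xy$ is an edge of $H_k(A)$ for some $3\ell$-spread set $A$ containing $y$ and all positions;
\item \emph{join} two tokens whose positions are adjacent in $H_k(A)$, where $A$ is the set of all positions.
\end{itemize}
In either case, let $T_k\subseteq W_k$ be a connected set witnessing the edge used.

We can join every pair of tokens once, using a block of $4^t$ steps for each pair. Suppose that a block starts with the tokens on $A$ and ends with step $k$. Each vertex of $A$ is within distance $3\ell$ of at most one vertex of $A_k$. So there is a set $A'\subseteq A_k\sm A$ of size $t$ such that $A\cup A'$ is $3\ell$-spread. Consider the family of $t$-subsets of $A\cup A'$ that the tokens can have reached at a given time. The transpositions along the edges of a connected graph generate all permutations of its vertices, and each of them either fixes the set of positions or acts as a move. Hence the family grows at every step until it contains all $\binom{2t}{t}\le4^t$ subsets. We can thus bring the tokens to $A'$ before step $k$. As $H_k(A')$ is complete, we can then join the desired pair.

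If a token is on $x$ after step $k$, where $0\le k\le s$, call $\sigma_x[h_{k+1},h_k]$ its \emph{$k$th segment}. The \emph{trace} of a token is the union of its segments and of the sets $T_k$ used for its moves. Each trace is connected, and a set $T_k$ used for a join meets the two traces concerned.

The $k$th and $k'$th segments of distinct tokens are far. Indeed, if $|k-k'|\le1$ they come from distinct vertices of a $3\ell$-spread set, and otherwise their distances to $U$ differ by at least $100c$. The sets $T_k$ are pairwise far. Finally, $T_k$ is far from all segments of a token not involved in step $k$. This holds by definition for the $(k-1)$th and $k$th segments, and by (W3) for the others. So the traces and the sets used for joins form a $q$-fat model of $K_t$, a contradiction.
\end{proof}

Fix $k$ as in Claim~\ref{cl:flat}. Let $\Pi\subseteq Q$ be maximal such that the vertices $p_b$ ($b\in\Pi$) are pairwise at distance at least $20c$. For each $x\in Q$, choose a portal $\beta(x)$ with $d(p_x,p_{\beta(x)})<20c$. Then $d(x,\beta(x))\le2h+20c\le2\ell$. Next, follow a path in $N_{2c}(O)$ from $p_x$ to $p_{\beta(x)}$, and stop at the first vertex within distance $4c$ of some $p_b$ with $b\in\Pi$. This defines $\rho_x$ and $\pi(x)=b$. Note that $\pi(x)$ may be very distant from $x$.

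Call a vertex \emph{free} if it is far from $\sigma_b$ for every $b\in\Pi$. By~\eqref{eq:near}, all vertices of $\rho_x$ except possibly the last are free. Two portals $b,b'$ are \emph{related} if $p_b$ and $p_{b'}$ lie in a connected subset of $W_k$ whose non-free vertices can be covered by five sets of weak diameter at most $40c$. Each portal is related to itself.

\begin{claim}\label{cl:classes}
The portals can be partitioned into at most $4^{22t}$ classes so that related portals of the same class are at distance at most $12\ell$.
\end{claim}
\begin{proof}
This asks for a proper coloring of a graph on $\Pi$, so by compactness it suffices to treat a finite subset $\Pi_0$. Take a finite connected subset of $N_{2c}(O)$ containing $p_b$ for all $b\in\Pi_0$. List it as $v_1,v_2,\dots$ so that every initial segment is connected. For $b\in\Pi_0$, let $\tau(b)$ be the least $n$ with $d(v_n,p_b)\le4c$. These numbers are distinct. The set
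$$D_n=\{v_1,\dots,v_n\}\cup\bigcup_{b\in\Pi_0,\ \tau(b)\le n}N_{4c}(p_b)$$
is connected and lies in $N_{6c}(O)$. It is far from $\sigma_b$ whenever $\tau(b)>n$. For $v_1,\dots,v_n$ this follows from~\eqref{eq:near}. A vertex of another ball $N_{4c}(p_{b'})$ that is near $\sigma_b$ would be within distance $8c$ of $p_b$ by~\eqref{eq:level}, giving $d(p_b,p_{b'})\le12c$.

Let $I_b$ be the interval from $\min\{\tau(b'):b'\in\Pi_0\text{ is related to }b\}$ to $\tau(b)$. Related portals have intersecting intervals. By Lemma~\ref{lem:intervals}, it is enough to show that no integer $n$ lies in the intervals of a $6\ell$-spread set of $22t+1$ portals.

Suppose otherwise. Then $22t$ of these portals satisfy $\tau(b)>n$; let them form the set $A$. Each $b\in A$ is related to a portal $b'$ with $\tau(b')\le n$. A set $J_b$ witnessing this contains $p_b$ and meets $D_n$. The paths $\sigma_a$ ($a\in A$) are pairwise at distance more than $4\ell$, so $J_b$ is near at most five of them. Join distinct $a,b\in A$ if $J_a$ is near $\sigma_b$ or $J_b$ is near $\sigma_a$. All subgraphs of this graph have average degree at most $10$, so it is $11$-colorable and has a stable set $A'$ of size $2t$. The sets $D_n\cup J_a\cup J_b$ show that $H_k(A')$ is complete, contrary to the choice of $k$.
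\end{proof}

Classify each $x\in Q$ according to the class of $\beta(x)$. Suppose that $x$ and $y$ are in the same class, and that $v\in\Gamma_x$ and $w\in\Gamma_y$ satisfy $d(v,w)\le3c$. If $v\in\sigma_x$ and $w\in\sigma_y$, then $d(x,y)\le2\ell+3c$. So we may assume that $v\notin\sigma_x$, and hence $v\in N_{7c}(O)$. For $z\in\{x,y\}$, the set
$$\Gamma'_z=N_{20c}(p_z)\cup\rho_z\cup N_{5c}(p_{\pi(z)})$$
is a connected subset of $W_k$ containing $p_{\beta(z)}$. We have $v\in\Gamma'_x$. We also have $w\in\Gamma'_y$, since $w\in\sigma_y$ implies $d(w,p_y)\le11c$ by~\eqref{eq:level}. The union of $\Gamma'_x$, $\Gamma'_y$, and a geodesic from $v$ to $w$ shows that $\beta(x)$ and $\beta(y)$ are related. Therefore $d(x,y)\le2\ell+12\ell+2\ell$.
\end{proof}

We now formulate the statement to be proved by induction. A \emph{$c$-gauge} for a set $Z$ is a pseudometric $\mu$ on $N_c(Z)$ such that $\mu(v,w)\le1$ whenever $d(v,w)\le c$. A \emph{spider} consists of a connected set, its \emph{body}, and a possibly empty family of paths meeting the body, its \emph{legs}. For integers $j\ge0$, $c\ge2$, and $\Lambda\ge1$, a \emph{$(j,c,\Lambda)$-configuration} consists of a set $Z\subseteq V(G)$, a $c$-gauge $\mu$ for $Z$, and $j$ spiders such that
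\begin{itemize}
\item distinct spiders, legs included, are far from each other;
\item every body is at distance at least $c+1$ from $Z$; and
\item every leg has length at most $\Lambda$.
\end{itemize}
Links and cuts are taken with respect to $\mu$. In particular, paths of length at most $c$ are $1$-links.

A set $X\subseteq Z$ is \emph{$(c,M)$-shielded from} one of the spiders if there are at most $M$ sets, called \emph{guards}, such that
\begin{itemize}
\item each guard is a leg of this spider or a connected subset of $N_c(Z\sm X)\sm X$; and
\item each leg of this spider that meets $X$ is near some guard.
\end{itemize}
The set $X$ is \emph{$(c,M)$-shielded} if this holds for at least one spider. When $j=0$, no set is shielded.

\begin{thm}\label{thm:main}
For each $j\in\{0,\dots,t\}$ there are integers $c\ge2$ and $M\ge1$, depending only on $t$ and $j$, with the following property. In every $(j,c,\Lambda)$-configuration, $Z$ splits into $(c,M)$-shielded sets, with a constant depending only on $t$, $j$, and $\Lambda$.
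\end{thm}

The proof is by downward induction on $j$. From now on, ``splits'' always refers to a constant depending only on $t$, $j$, and $\Lambda$. By Lemma~\ref{lem:split}(i), we may split repeatedly, provided that the number of rounds is bounded in terms of these parameters.

\begin{lem}\label{lem:base}
Theorem~\ref{thm:main} holds for $j=t$.
\end{lem}
\begin{proof}
Let $m=\binom t2$, $c=2m+1$, and $M=2m$. Identify the spiders with the vertices of $K_t$, and order the edges of $K_t$. Say that a connected set $X\subseteq Z$ has \emph{rank} $k$ if for each of the first $k$ edges $e$ there is a set $P_e$ such that
\begin{itemize}
\item $P_e$ is the union of a connected set $T_e\subseteq N_m(Z\sm X)$ and two legs meeting $T_e$, one from each end of $e$; and
\item the sets $P_e$ are pairwise far, and at distance at least $m-k+1$ from $X$.
\end{itemize}
The components of $Z$ have rank $0$. No set has rank $m$, since the sets $P_e$ and the bodies would form a $q$-fat model of $K_t$. So it suffices to show that a set $X$ of rank $k<m$ is shielded or splits into sets of rank $k+1$.

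Consider the two spiders at the ends of the next edge. Suppose that, for one of them, every leg meeting $X$ is near some $P_e$. Then $X$ is shielded from this spider, the guards being the sets $T_e$ and its own legs used so far. Otherwise the two spiders have legs $L$ and $L'$ that meet $X$ and are far from all the sets $P_e$.

Let $h=m-k$. Apply Lemma~\ref{lem:split}(iv) to $N_h(X)$, and then Lemma~\ref{lem:split}(ii) with $a=1$. This splits $X$ into sets $X'$ for which some connected set $T\subseteq N_h(X)\sm N_h(X')$ meets $L$ and $L'$. Such a set $T$ is far from all the sets $P_e$, and lies in $N_m(Z\sm X')$. The set $N_h(L\cup L')$ is covered by $2\Lambda$ sets of weak diameter at most $2h+1\le c$. So by Lemma~\ref{lem:split}(iii), $X'$ splits into sets disjoint from $N_h(L\cup L')$. These have rank $k+1$, with $T\cup L\cup L'$ serving for the new edge.
\end{proof}

The next lemma deals with the difficulty described in the outline.

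\begin{lem}\label{lem:detach}
Suppose that Theorem~\ref{thm:main} holds for $j+1$ with integers $c$ and $M$. Define $\ell$ by~\eqref{eq:const}, and let $c'=20\ell$. Consider a $(j,c',\Lambda)$-configuration and a connected set $U$ such that $d(U,Z)\ge\ell$ and $N_\ell(U)$ is far from all the spiders. Then $Z$ splits into sets each of which is $(c',M)$-shielded or disjoint from $N_\ell(U)$.
\end{lem}
\begin{proof}
Let $Q=Z\cap N_\ell(U)$, and for $x\in Q$ fix a geodesic $\sigma_x$ of length $\ell$ from $x$ to $U$. The \emph{height} of a vertex $v$ is $\ell-d(v,U)$. Vertices of $Z$ have height at most $0$, and $\sigma_x(i)$ has height $i$. For $0\le a\le\ell$, the vertices of height at least $a$ form a connected set. We call the $j$ given spiders \emph{old}. Each new spider below lies in $N_\ell(U)$, and so is far from the old ones.

\smallskip
\noindent\emph{Step 1: finding the rows.}
Let $X\subseteq Z$, and let $h=h_k$ with $1\le k\le s$. Take a new spider whose body consists of the vertices of height at least $h+2c$ and whose legs are the paths $\sigma_x$. With the old spiders and $\mu$, it gives a $(j+1,c,\max(\Lambda,\ell))$-configuration on $N_h(X)$. By the hypothesis and Lemma~\ref{lem:split}(ii), $X$ splits into sets $X'$ such that $N_h(X')$ lies in a shielded set of this configuration. Since $N_h(X)\sm N_h(X')\subseteq N_h(X\sm X')$, every guard that is not a leg is contained in
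\begin{equation}\label{eq:guard}
N_{h+c}(X\sm X')\sm N_h(X').
\end{equation}
If the spider concerned is old, then $X'$ is $(c',M)$-shielded in $Z$, and we leave it alone. Otherwise every $\sigma_x$ with $x\in Q\cap X'$ is near one of the guards.

Do this for $k=1,\dots,s$ in turn. It remains to split a set $X_s$ that arises from a sequence $Z=X_0\supseteq X_1\supseteq\dots\supseteq X_s$ in which the second outcome occurs in every round. For each $x\in Q\cap X_s$, choose from each round a guard near $\sigma_x$. These choices partition $Q\cap X_s$ into at most $M^s$ \emph{groups}, which we remove one at a time.

If one of the guards of a group is a leg, then the group has weak diameter at most $3\ell+2\le c'$, and Lemma~\ref{lem:split}(iii) removes it. Otherwise its guards $O_1,\dots,O_s$ satisfy the hypotheses of Lemma~\ref{lem:wall}, with the group in the role of $Q$. Indeed, by~\eqref{eq:guard} we have $d(O_k,X_k)>h_k$, while $O_{k'}\subseteq N_{h_{k'}+c}(X_k)$ for $k'>k$. This gives (W1), and (W2) holds by choice. For (W3), note that the vertices of $O_k$ have height at most $h_k+c$ and are at distance more than $h_k$ from every $x\in X_s$.

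Apply Lemma~\ref{lem:wall} to the group, and keep the notation of that lemma. It now suffices to show, for each of the at most $4^{22t}$ classes $Q'$ and each $Y\subseteq X_s$, that $Y$ splits into sets that are $(c',M)$-shielded in $Z$ or disjoint from $Q'$.

\smallskip
\noindent\emph{Step 2: changing the gauge.}
Let
$$Z^+=Y\cup\bigcup_{x\in Q'\cap Y}\Gamma_x .$$
We have $\Gamma_x\sm\sigma_x[0,h]\subseteq N_{7c}(O)$ and $O\subseteq N_{h+c}(Z\sm X_s)$. Hence
\begin{equation}\label{eq:gamma}
Z^+\subseteq N_\ell(Z)\quad\text{and}\quad \Gamma_x\subseteq N_{h+2c}(O)\subseteq N_{2\ell}(Z\sm X_s).
\end{equation}
The vertices of $Z^+$ have height at most $h+5c$, and those outside the balls $N_{5c}(p_b)$, $b\in\Pi$, have height at most $h+3c$.

Define $\varphi:Z^+\to Y$ as follows. It is the identity on $Y$, and it sends any other vertex $v$ to some $x\in Q'\cap Y$ with $v\in\Gamma_x$. Since $d(O,Y)>h\ge100c$, a vertex of $Y$ within distance $3c$ of $\Gamma_x$ is within distance $3c$ of $\sigma_x[0,h]$, and so within distance $\ell$ of $x$. Together with Lemma~\ref{lem:wall}, this has two consequences:
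\begin{itemize}
\item if $v,w\in Z^+$ and $d(v,w)\le3c$, then $d(\varphi(v),\varphi(w))\le16\ell$;
\item if $x\in Q'\cap Y$ and $v\in\Gamma_x$, then $d(\varphi(v),x)\le16\ell$.
\end{itemize}
Extend $\varphi$ to $N_c(Z^+)$ by giving each vertex the value of a nearest vertex of $Z^+$, and put $\mu^+(v,w)=\mu(\varphi(v),\varphi(w))$. As $16\ell\le c'$, this is a $c$-gauge for $Z^+$. It agrees with $\mu$ on $Y$, and it makes each $\Gamma_x$ with $x\in Q'\cap Y$ a $2$-link of $Z^+$.

\smallskip
\noindent\emph{Step 3: using the portals.}
Take a new spider whose body consists of the vertices of height at least $h+7c$, and whose legs are the paths $L_b=\sigma_b[h+5c,h+7c]$ for $b\in\Pi$. These legs are pairwise far. With the old spiders and $\mu^+$, we obtain a $(j+1,c,\max(\Lambda,\ell))$-configuration on $Z^+$. Apply the hypothesis to it, and then Lemma~\ref{lem:split}(ii) with $a=2$. This splits $Y$ into sets $Y'$ such that some shielded set $X^+$ of this configuration contains $Y'$ and every $\Gamma_x$ with $x\in Q'\cap Y'$.

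By~\eqref{eq:gamma}, we have $Z^+\sm X^+\subseteq N_{2\ell}(Z\sm Y')$. So if $X^+$ is shielded from an old spider, the same guards show that $Y'$ is $(c',M)$-shielded in $Z$.

Suppose instead that $X^+$ is shielded from the new spider. Let $x\in Q'\cap Y'$ and $b=\pi(x)$. The leg $L_b$ meets $\Gamma_x\subseteq X^+$, so it is near a guard. Assume that this guard is not a leg. Then some $w\in Z^+\sm X^+$ satisfies $d(w,L_b)<c+1\le2c$. This vertex has height more than $h+3c$, so it lies in a ball $N_{5c}(p_{b'})$ with $b'\in\Pi$. Now $d(p_b,p_{b'})<7c+2c+5c$, which forces $b'=b$. But then $w\in\Gamma_x\subseteq X^+$, a contradiction.

Thus the guard is a leg, and it must be $L_b$ itself. It follows that $\pi$ takes at most $M$ values on $Q'\cap Y'$. If $\pi(x)=\pi(y)$ for $x,y\in Q'\cap Y'$, then $\Gamma_x$ meets $\Gamma_y$, so $d(x,y)\le16\ell$ and $\mu(x,y)\le1$. Hence $M$ applications of Lemma~\ref{lem:split}(iii) split $Y'$ into sets disjoint from $Q'$.
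\end{proof}

It remains to let $U$ grow. This takes an unbounded number of rounds, so Lemma~\ref{lem:split}(i) does not apply. We use the spare colors to prevent a chain from crossing more than two rounds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:base}, we may assume that $j<t$ and that the theorem holds for $j+1$. Let $\ell,c',M$ be as in Lemma~\ref{lem:detach}, and let $C$ be the splitting constant it provides for $\Lambda$. We prove the theorem for $j$ with the integers $c'+4\ell$ and $M+1$. Consider a $(j,c'+4\ell,\Lambda)$-configuration, and fix $R\ge1$. We may assume that $Z$ is connected.

\smallskip
\noindent\emph{Step 1: the growing set.}
We construct connected sets $U_0\subseteq U_1\subseteq\cdots$, starting from $U_0=\{z_0\}$ for some $z_0\in Z$. Write
$$Y_n=Z\sm N_\ell(U_n),\quad Z_n=\{v\in N_\ell(Z):d(v,U_n)\ge\ell\},\quad Q_n=Z_n\cap N_\ell(U_n).$$
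We will maintain that
\begin{equation}\label{eq:inv}
U_n\subseteq N_{2\ell}(Z\sm Y_n).
\end{equation}
In particular, $N_\ell(U_n)$ is far from the bodies. Disregard, for this round only, the legs that are near $N_\ell(U_n)$. Then Lemma~\ref{lem:detach} applies to $Z_n$ and $U_n$. Let $S_n$ be a resulting $(R_n,CR_n)$-cut of $Z_n$, with color classes $V^n_1,V^n_2,V^n_3$, where
$$R_n=13R\ \text{ for odd $n$},\qquad R_n=(13C+2)R\ \text{ for even $n$}.$$
Call a piece of $S_n$ \emph{attached} if it meets $Q_n$. Attached pieces are $(c',M)$-shielded in $Z_n$. Being linked to $S_n$ will always mean being linked in $Z_n$.

Consider the subgraph induced by the union of the attached pieces and of all $6R$-links of $Z_n$ that meet $S_n\cup Q_n$. Let $E_n$ be the union of its components that meet $Q_n$. Then $E_n$ contains $Q_n$ and all attached pieces. Let $U_{n+1}$ be the union of $U_n$, $E_n$, and a geodesic of length $\ell$ from each vertex of $Q_n$ to $U_n$. This set is connected. Every vertex of $E_n$ is within distance $\ell$ of a vertex of $Z$, which is then not in $Y_{n+1}$. So~\eqref{eq:inv} is maintained.

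For $y\in Z$, let $\lambda_n(y)$ be the least number of steps in an $R$-chain of $Z$ from $y$ to $Z\sm Y_n$. Note that $\lambda_n\ge\lambda_{n+1}$.

\begin{claim}\label{cl:layers}
Let $n\ge0$ and $y\in Y_n$.
\begin{enumerate}[(a)]
\item If $y\in Y_{n+1}$, then $\lambda_n(y)\ge7$.
\item If $\lambda_{n+1}(y)\le4$, then $y$ lies in an attached piece of $S_n$ or is $11R$-linked to $S_n$.
\item If $1\le\lambda_{n+1}(y)\le4$, then $y\notin S_n$ and $y$ is $11R$-linked to $S_n$.
\end{enumerate}
\end{claim}
\begin{proof}
(a) If $\lambda_n(y)\le6$, then some $6R$-link of $Z$ contains a path from $y$ to $Z\sm Y_n$. Stopped at its first vertex outside $Y_n$, this path is a $6R$-link of $Z_n$ meeting $Q_n$. Hence $y\in E_n$, and so $y\notin Y_{n+1}$.

(b) Stopping a path in the same way and using (a), we see that $y$ is $4R$-linked in $Y_n$ to a vertex $z\in Y_n\sm Y_{n+1}$, possibly $y$ itself. A shortest path from $z$ to $U_{n+1}$ has length at most $\ell$, lies in $N_\ell(Z)$, and ends in $E_n\cup N_\ell(U_n)$. It can enter $N_\ell(U_n)$ only through $Q_n\subseteq E_n$, so it reaches $E_n$ without leaving $Z_n$. Thus some $5R$-link $J$ of $Z_n$ contains $y$ and meets $E_n$. Every vertex of $Q_n$ lies in $S_n$ or in an attached piece. So by the definition of $E_n$, some $11R$-link through $y$ meets $S_n$ or an attached piece. If it avoids $S_n$, it lies inside that piece.

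(c) Here $y\in Y_{n+1}$, so $y\notin E_n$, and $y$ is in no attached piece. If $y$ were in $S_n$, then $J$ would be contained in $E_n$. The rest follows from (b).
\end{proof}

By (a), all neighbors in $Z$ of a vertex of $Y_{n+1}$ are in $Y_n$. As $Z$ is connected and $z_0\notin Y_0$, no vertex belongs to all the sets $Y_n$.

\smallskip
\noindent\emph{Step 2: the cut and its colors.}
Let
$$F_n=\{y\in Y_n\sm Y_{n+1}:\ \lambda_n(y)\ge4\text{ and $y$ is not $12R$-linked to $S_n$}\},$$
and let $S=Z\sm\bigcup_{n\ge0}F_n$. We note that
\begin{equation}\label{eq:F}
\text{every $R$-link of $Z$ that meets $F_n$ lies in $Y_n\sm Y_{n+1}$.}
\end{equation}
Indeed, such a link lies in $Y_n$ because $\lambda_n\ge3$ on it. A vertex of it in $Y_{n+1}$ would be $11R$-linked to $S_n$ by (c), contrary to the definition of $F_n$.

Put $Y_{-1}=Z_{-1}=Z$ and $\lambda_{-1}=\infty$, and let $V^{-1}_i=\{y\in Z:\mu(y,z_0)\le5R\}$ for $i=1,2,3$. This set contains every vertex with $\lambda_0\le4$. Give a vertex $y\in Z$ color $i$ if, for some $n\ge-1$,
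\begin{equation}\label{eq:rule}
y\in V^n_i,\qquad \lambda_n(y)\ge4,\qquad\text{and}\qquad \lambda_{n+1}(y)\in\{0,1,2,3,4\}\sm\{i\}.
\end{equation}
By (a) and (c), a vertex with $1\le\lambda_n(y)\le4$ for some $n\ge0$ satisfies $\lambda_{n-1}(y)\ge7$ and lies in two of the sets $V^{n-1}_i$. So it gets at least one color, and at least two if $\lambda_n(y)=4$.

Every $y\in S$ gets a color. This is clear if $y\notin Y_0$, so let $y\in Y_n\sm Y_{n+1}$ with $n\ge0$. We have just treated the case $\lambda_n(y)\le3$. Otherwise $y$ is $12R$-linked to $S_n$, so it lies in some $V^n_i$ and~\eqref{eq:rule} applies.

Now let $y\in F_n$ be $R$-linked to a vertex $z\in S$. If $\lambda_n(y)=4$, then $y$ has two colors. Otherwise $\lambda_n(z)\ge4$, so $z$ is $12R$-linked to $S_n$ by~\eqref{eq:F}. Hence $y$ is $13R$-linked to $S_n$. As $y\notin S_n$, it again has two colors.

\smallskip
\noindent\emph{Step 3: the color classes are small.}
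Suppose that $y$ gets color $i$ by~\eqref{eq:rule} with index $n$. Then $\lambda_m(y)\ge4$ for $m\le n$, and $\lambda_{n+1}(y)\ne i$, and $\lambda_m(y)=0$ for $m\ge n+2$ by (a). So no $\lambda_m$ takes the value $i$ on a vertex of color $i$.

Consider an $R$-chain of color $i$. Each $\lambda_m$ changes by at most $1$ at each step, so it exceeds $i$ on all terms of the chain or on none. Let $m\ge-1$ be the largest index for which it exceeds $i$. By the previous paragraph, every term gets its color with index $m-1$ or $m$. If $m=-1$, the chain has $\mu$-diameter at most $10R$.

Otherwise the terms lie in $V^{m-1}_i\cup V^m_i$. Since $\lambda_m\ge2$ on them, the links of the chain lie in $Y_m\subseteq Z_{m-1}\cap Z_m$. Within $Y_m$, the color class with the odd index is $(R,13CR)$-small, and the other is $((13C+2)R,\,C(13C+2)R)$-small. By Observation~\ref{obs:union}, the ends of the chain are at $\mu$-distance at most $C^*R$, where $C^*=(C+2)(13C+2)$. Thus $S$ is an $(R,C^*R)$-cut of $Z$.

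\smallskip
\noindent\emph{Step 4: the pieces are shielded.}
Let $X$ be a piece of $S$. By~\eqref{eq:F} it lies in a single $F_n$, and by (b) it lies in an attached piece $X^+$ of $S_n$. Take guards showing that $X^+$ is $(c',M)$-shielded in $Z_n$. Add $N_\ell(U_n)$ as a further guard, to account for the disregarded legs. This set is connected and disjoint from $X$, and it lies in $N_{3\ell}(Z\sm X)$ by~\eqref{eq:inv}.

To conclude that $X$ is $(c'+4\ell,M+1)$-shielded, we only need that $Z_n\sm X^+\subseteq N_{4\ell}(Z\sm X)$. Let $w\in Z_n\sm X^+$, and take a geodesic of length at most $\ell$ from $w$ to a vertex $z\in Z$. We are done unless $z\in X$. In that case the geodesic is not contained in $Z_n$, since otherwise it would be a $1$-link meeting both $S_n$ and $F_n$. So it meets $N_\ell(U_n)$, and $w\in N_{4\ell}(Z\sm X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
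We may assume that $G$ is connected and $t\ge2$. Apply Theorem~\ref{thm:main} with $j=0$, $\Lambda=1$, $Z=V(G)$, and $\mu=d/c$. As no set is shielded, we obtain a $(1,C')$-cut with no pieces, where $c$ and $C'$ depend only on $t$. So every vertex has a color; keep one of them. Vertices joined by a path with at most $q$ edges are $1$-linked. Hence any two vertices of a monochromatic $q$-component are joined by a path with at most $C'cq$ edges.
\end{proof}

\section{Extension to length spaces}\label{sec:length}

A \emph{length space} is a metric space in which the distance between two points is the infimum of the lengths of the paths joining them. Connected Riemannian manifolds and connected edge-weighted graphs, with their edges viewed as segments, are examples. For real $r>0$, we define $r$-fat minors and monochromatic $r$-components as for graphs, with path-connected sets in the models.

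\begin{thm}\label{thm:length}
Let $C$ be the constant of Theorem~\ref{thm:intro}, and let $r>0$. Every length space with no $r$-fat $K_t$ minor has a $3$-coloring in which each monochromatic $r$-component has diameter at most $3Cr$.
\end{thm}
\begin{proof}
Let $(X,\delta)$ be the space, and let $G$ be the graph on $X$ in which distinct points are adjacent if their distance is less than $r$. Subdividing nearly shortest paths shows that the usual graph distance $d_G$ satisfies
$$\delta/r\le d_G\le\delta/r+1 .$$
Suppose that $G$ has a $3$-fat model of $K_t$. Sets that are at distance at least $3$ in $G$ are at distance at least $2r$ in $X$. Replace each edge inside a set of the model by a path of $X$ of length less than $r$. This only adds points within distance $r/2$ of that set, so it produces an $r$-fat model in $X$, a contradiction.

Now apply Theorem~\ref{thm:intro} to $G$ with $q=3$. Every monochromatic $r$-component of $X$ lies in a monochromatic $3$-component of $G$, and so has diameter at most $3Cr$.
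\end{proof}

In particular, a connected Riemannian manifold or a Cayley graph of asymptotic dimension at least $3$ contains every finite graph as an $r$-fat minor, for every $r$.

\section{Conclusion}\label{sec:conclusion}

Three colors suffice as soon as some finite graph is absent from the large-scale geometry of $G$. The number of colors and the linear dependence on $q$ in Theorem~\ref{thm:intro} are best possible. The constant $C$, on the other hand, is enormous, mostly because Lemma~\ref{lem:detach} treats its $M^s$ groups one after another.

\begin{quest}
Does Theorem~\ref{thm:intro} hold with a constant $C$ that is polynomial in $t$?
\end{quest}

Crouch and Liu~\cite{CL} showed that graphs excluding a minor can be colored from arbitrary lists of size $3$ with monochromatic components of bounded weak diameter. Our cuts rely on all vertices having the same three colors available, so the proof above does not address the following.

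\begin{quest}
Can graphs with no $q$-fat $K_t$ minor be colored from arbitrary lists of size $3$ so that the weak diameter of the monochromatic components is bounded in terms of $q$ and $t$?
\end{quest}

\end{document}
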